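\documentclass[preprint,12pt,fleqn]{elsarticle}

\usepackage{amssymb,amsfonts,amsmath,amsthm}
\usepackage[english]{babel}
\usepackage{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{nim}[thm]{}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\PSigmaL}{\mathrm{P\Sigma L}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Od}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\Z}{\mathbb{Z}}
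\newcommand{\F}{\mathbb{F}}

\begin{document}

\begin{frontmatter}

\title{Local equivalences of block extensions\\ and Morita equivalences that are not basic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a $\bar G$-graded Morita equivalence between block extensions induces a graded Morita equivalence at a Brauer pair $(Q,e)$ as soon as its truncation to the image of $Q$ in $\bar G$ is basic. This assumption cannot be removed, even in characteristic zero: the principal $2$-blocks of $S_6$ and $\PSigmaL_2(25)$ are Morita equivalent over $\Z_2$, but no Morita equivalence between them is basic. This disproves the conjecture that Morita equivalences between blocks in characteristic zero have endopermutation source. We also find isomorphic blocks in characteristic $2$ with the same defect group and different fusion systems.
\end{abstract}

\end{frontmatter}

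\section{Introduction}\label{sec1}

Basic Morita equivalences between blocks, that is, those given by a bimodule with endopermutation source, go back to Puig \cite{PuLo}. They induce Morita equivalences between blocks of centralizers of $p$-subgroups \cite[7.7.4]{PuLo}, and also between blocks of normalizers \cite{PuZh}. Cocone\c t and Marcus \cite{CM} carried the notion over to blocks of normal subgroups. Cocone\c t, Marcus and Todea then proved in \cite[Theorem 1.2]{CMT} that a group graded basic Morita equivalence preserves the graded fusion groups of local pointed groups, and induces graded basic Morita equivalences between their normalizer algebras. Further invariants were obtained in \cite{CMT2}.

In this paper we ask how much of the hypothesis ``basic'' is needed for that theorem. In characteristic zero it was expected to be superfluous, since by a folklore conjecture (see \cite[Section 1]{Hu26}) every Morita equivalence between blocks over a complete discrete valuation ring of characteristic zero is basic. We prove that, at a given $p$-subgroup $Q$, only the part of the equivalence lying over $Q$ has to be basic. We then show that this remaining assumption cannot be dropped. In particular, the conjecture is false.

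We fix the following notation, and refer to \cite{The} and \cite{Ma} for background. Let $k$ be a field of characteristic $p>0$, not necessarily algebraically closed. Let $\Od$ be either $k$ or a complete discrete valuation ring with residue field $k$. Modules are finitely generated. Let $G$ and $G'$ be finite groups with epimorphisms onto a group $\bar G$, both written $g\mapsto\bar g$, and with kernels $H$ and $H'$. Let $b$ be a $G$-invariant block of $\Od H$ and $b'$ a $G'$-invariant block of $\Od H'$. The block extensions $A=\Od Gb$ and $A'=\Od G'b'$ are $\bar G$-graded, with $1$-components $B=\Od Hb$ and $B'=\Od H'b'$.

A \emph{Brauer pair} on $B$ is a pair $(Q,e)$, where $Q$ is a $p$-subgroup of $G$ and $e$ is a block of $B(Q)=kC_H(Q)\Br_Q(b)$. The map $g\mapsto(c_g,\bar g)$, where $c_g$ is conjugation by $g$, identifies
\[E(Q,e):=N_G(Q,e)/C_H(Q)\]
with a subgroup of $\Aut(Q)\times\bar G$. The local points $\delta$ of $Q$ on $B$ correspond to the simple $B(Q)$-modules $V_\delta$, and we say that $\delta$ belongs to $e$ if $V_\delta$ does. In that case the stabilizer of $V_\delta$ in $E(Q,e)$ is $E(Q_\delta):=N_G(Q_\delta)/C_H(Q)$. This is the group of $\bar G$-fusions of $Q_\delta$, by \cite[Proposition 4.2]{CMT}.

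Our local bimodules are a variant of the slashed modules of Dade \cite{Da78} and Biland \cite{Bi}, which Huang \cite{Hu24} used to construct local equivalences in the ungraded basic case. The counterexamples start from equivalences due to Koshitani and Lassueur \cite{KL}, and extend them by means of homogeneous central units. Such units come from Dade's theory of block extensions \cite{Da73}, and Eaton and Livesey \cite{EL} used them to extend Morita equivalences between blocks with abelian defect groups.

Section \ref{sec2} contains the preliminaries, and in Section \ref{sec3} we construct the multiplicity modules which take the place of the Brauer construction. The local equivalences are obtained in Section \ref{sec4}. In Section \ref{sec5} we compute a central unit in the principal $2$-block of $\PSL_2(q^2)$ extended by a field automorphism, and the counterexamples follow in Section \ref{sec6}.

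To state the results we need a relative form of \cite[Definition 4.2]{CM}.

\begin{defn}\label{defn11}
For a subgroup $R$ of $\bar G$, set
\[K_R=\{(g,g')\in G\times G'\mid \bar g=\bar g'\in R\},\qquad K=K_{\bar G}.\]
A \emph{$\bar G$-graded Morita equivalence} between $A$ and $A'$ is an $\Od K$-module $M$ whose restriction to $H\times H'$ is a $(B,B')$-bimodule inducing a Morita equivalence. A subgroup of $K$ is \emph{twisted diagonal} if its projections to $G$ and $G'$ are both injective.

We say that $M$ is \emph{basic over} $R$ if the indecomposable module $\Res^K_{K_R}M$ has a twisted diagonal vertex and an endopermutation source. It is \emph{basic} if it is basic over $\bar G$.
\end{defn}

Ordinary Morita equivalences between blocks are the case $\bar G=1$. In that case, if $k$ is algebraically closed, the condition on the vertex and the condition on the source are equivalent, by \cite[Corollary 7.4]{PuLo}.

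\begin{thm}\label{thmA}
Let $M$ be a $\bar G$-graded Morita equivalence between $A$ and $A'$, and let $(Q,e)$ be a Brauer pair on $B$ such that $M$ is basic over $\bar Q$. Then $M$ determines, up to $H'$-conjugacy, a Brauer pair $(Q',e')$ on $B'$ and an isomorphism $\lambda:Q\to Q'$ compatible with the maps to $\bar G$, such that the following hold.

{\rm 1)} The isomorphism $\lambda$ identifies $E:=E(Q,e)$ with $E(Q',e')$.

{\rm 2)} There is an $E$-graded Morita equivalence
\[kN_G(Q,e)e\sim kN_{G'}(Q',e')e'.\]
It is basic over every subgroup $T$ of $E$ for which $M$ is basic over $\bar Q\bar T$, where $\bar T$ is the image of $T$ in $\bar G$.

{\rm 3)} There is a bijection $\delta\mapsto\delta'$ between the local points belonging to $e$ and those belonging to $e'$, such that $E(Q_\delta)=E(Q'_{\delta'})$. The equivalence in {\rm 2)} restricts to an $E(Q_\delta)$-graded Morita equivalence
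\[kN_G(Q_\delta)e\sim kN_{G'}(Q'_{\delta'})e',\]
and the Clifford extensions of $V_\delta$ and $V_{\delta'}$ are isomorphic.

Moreover, $(Q,e)\mapsto(Q',e')$ induces a bijection between the $H$-classes of Brauer pairs on $B$ satisfying the hypothesis and the $H'$-classes of such pairs on $B'$.
\end{thm}

When $M$ is basic, this gives \cite[Theorem 1.2 and Corollary 8.2]{CMT}. When $Q\le H$, the hypothesis concerns only the equivalence between $B$ and $B'$, while the conclusion involves the whole of $N_G(Q,e)$.

The next theorem shows that the hypothesis is needed already when $|\bar G|=2$ and the equivalence between $B$ and $B'$ has trivial source. For an odd prime power $q$, let
\[H_q=\PSL_2(q^2),\qquad G_q=H_q\rtimes\langle\phi\rangle,\]
where $\phi$ is the field automorphism of order $2$. Let $\cA_q$ be the principal $2$-block of $\Od G_q$, graded by $G_q/H_q$. We write $m_2$ for the $2$-part of an integer $m$.

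\begin{thm}\label{thmB}
Let $p=2$ and let $\Od$ be arbitrary, for instance $\Z_2$. Let $q$ and $r$ be odd prime powers such that $(q^2-1)_2=(r^2-1)_2$.

{\rm 1)} There is a graded Morita equivalence between $\cA_q$ and $\cA_r$ whose restriction to $H_q\times H_r$ has trivial source.

{\rm 2)} If $q\not\equiv r\pmod 4$, then the principal block of $kC_{G_q}(\phi)$ is not Morita equivalent to the principal block of $kC_{G_r}(u)$ for any involution $u\in G_r$. Consequently, no Morita equivalence between $\cA_q$ and $\cA_r$, graded or not, is basic.
\end{thm}

The smallest instance of 2) is $G_3\simeq S_6$ and $G_5=\PSigmaL_2(25)$, with defect group $D_8\times C_2$. By Dirichlet's theorem there are instances with defect group $D_{2^n}\times C_2$ for every $n\ge3$.

\begin{cor}\label{corC}
Let $p=2$.

{\rm 1)} For every $m\ge1$ there are $m+1$ Morita equivalent principal blocks over $\Od$, no two of which are related by a basic Morita equivalence.

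{\rm 2)} The principal block of $\Od[S_6\times\PSigmaL_2(25)]$ has a Morita self-equivalence which is not basic.
\end{cor}

Thus the group of self-equivalences with endopermutation source, studied in \cite{BKL}, can be a proper subgroup of the Picard group in characteristic zero.

In characteristic $2$, an equivalence which is basic over the trivial subgroup need not even preserve the fusion system.

\begin{thm}\label{thmD}
Assume that $\Od$ has characteristic $2$. Let $\Gamma=H_q\rtimes\langle g\rangle$, where $g$ has order $4$ and acts as $\phi$. The principal blocks of $\Od\Gamma$ and $\Od[H_q\times C_4]$ are isomorphic as $C_4$-graded algebras, by an isomorphism which is the identity on the $1$-component. Their defect groups are isomorphic, but their fusion systems are not.
\end{thm}

Isomorphic blocks in characteristic $2$ with non-isomorphic defect groups are known from the solution of the modular isomorphism problem in \cite{GMR}. In Theorem \ref{thmD} the defect group is the same; for $q=3$ it is $D_8\times C_4$.

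%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Preliminaries}\label{sec2}

\begin{nim}\label{n:graded}
We use the following facts from \cite[Theorems 5.1.2 and 5.1.18]{Ma}. If $M$ is a $\bar G$-graded Morita equivalence, then $\tilde M=\Ind_K^{G\times G'}M$ is a $\bar G$-graded $(A,A')$-bimodule inducing a Morita equivalence. For $R\le\bar G$, the restriction of $M$ to $K_R$ is an $R$-graded Morita equivalence between the truncations $A_R$ and $A'_R$. If $V'$ is a $B'$-module and $V=M\otimes_{B'}V'$, then $\tilde M$ sends the graded module $A'\otimes_{B'}V'$ to $A\otimes_BV$. Hence $V$ and $V'$ have the same stabilizer in $\bar G$, and isomorphic Clifford extensions.
\end{nim}

\begin{nim}\label{n:type}
Let $N\le K$. We say that an $\Od N$-module is \emph{of basic type} if it is a direct summand of a direct sum of modules $\Ind_Y^NV$, where $Y$ is a twisted diagonal $p$-subgroup of $N$ and $V$ is an endopermutation $\Od Y$-module.

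Restrictions and direct summands of endopermutation modules are endopermutation modules. By the Mackey formula, a module is therefore of basic type if and only if all its indecomposable summands have twisted diagonal vertices and endopermutation sources. The property is preserved by restriction, by conjugation in $K$, and by reduction from $\Od$ to $k$. In particular, if $M$ is basic over $R$, then $M$ and $k\otimes_\Od M$ are basic over every subgroup of every conjugate of $R$.
\end{nim}

\begin{nim}\label{n:dade}
Let $X$ be a finite $p$-group. On permutation $kX$-modules, the Brauer construction $U\mapsto U(X)$ commutes with tensor products and duals. An endopermutation $kX$-module $U$ is \emph{capped} if $\End_k(U)(X)\ne0$. For indecomposable $U$ this means that $U$ has vertex $X$. Two capped endopermutation modules $T$ and $U$ have the same class in the Dade group if and only if $T^*\otimes U$ is a permutation module.

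Let $Z$ be an abelian $p$-group. For $Y<Z$, let $I_Y$ be the augmentation ideal of $k[Z/Y]$. Then $\End_k(I_Y)$ is the direct sum of $k$ and a free $k[Z/Y]$-module. By Dade's classification \cite{Da78}, the Dade group of $Z$ is the direct sum of the cyclic groups generated by the classes of the $I_Y$. This holds over any field $k$: the $I_Y$ are defined over $\F_p$, and extension of scalars is injective on Dade groups by the Noether--Deuring theorem.
\end{nim}

For a $kX$-module $U$, consider the group
\[\Gamma(U)=\{(\sigma,t)\in\Aut(X)\times\mathrm{GL}(U)\mid t(xu)=\sigma(x)t(u)\text{ for all }x\in X,\ u\in U\}.\]
It acts on $\End_k(U)$ by conjugation with $t$, and hence on $\End_k(U)(X)$. The following result is due to Dade and Puig \cite{Pu86}. We include a proof, as we need it over an arbitrary field.

\begin{lem}\label{l:split}
Let $U$ be a capped endopermutation $kX$-module, and let $S=\End_k(U)$. There is a $k\Gamma(U)$-module $\bar U$ and an isomorphism $S(X)\simeq\End_k(\bar U)$ of $\Gamma(U)$-algebras, such that $(1,a)$ acts on $\bar U$ as $\Br_X(a)$ for all $a\in(S^X)^\times$.
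\end{lem}

\begin{proof}
We argue by induction on $|X|$, the case $X=1$ being clear. Let $Z=Z(X)\neq 1$. Write the class of $\Res_ZU$ as $\sum_{Y<Z}n_Y[I_Y]$, where $n_Y$ is the least nonnegative choice if $[I_Y]$ has finite order. The $n_Y$ are unique, so $n_{\sigma(Y)}=n_Y$ for all $(\sigma,t)\in\Gamma(U)$. Hence $\Gamma(U)$ acts, through $\sigma|_Z$, on
\[T=\bigotimes_{Y<Z}I_Y^{\otimes n_Y},\]
where a negative power means a power of the dual. By \ref{n:dade}, we have $\End_k(T)(Z)=k$, and $T^*\otimes U$ is a permutation $kZ$-module. The group $\Gamma(U)$ acts diagonally on $U_1=(T^*\otimes U)(Z)$, and
\[\End_k(U_1)\simeq\End_k(T^*\otimes U)(Z)\simeq S(Z)\]
as $\Gamma(U)$-algebras. The element $(1,a)$ acts on $U_1$ as $\Br_Z(a)$.

Let $X$ act on $U_1$ through the homomorphism $x\mapsto(c_x,x_U)\in\Gamma(U)$, where $x_U$ is the action of $x$ on $U$. An element $z\in Z$ acts as $\Br_Z(z_U)$. This is central in $S(Z)$ and has $p$-power order, so it equals $1$. Thus $U_1$ is an endopermutation $k[X/Z]$-module, and $\End_k(U_1)(X/Z)\simeq S(X)\ne0$. The action on $U_1$ gives a homomorphism $\Gamma(U)\to\Gamma(U_1)$ sending $(1,a)$ to $(1,\Br_Z(a))$. We may now take for $\bar U$ the module given by the induction hypothesis for $U_1$.
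\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Multiplicity modules}\label{sec3}

In this section $X$ is a finite $p$-group, and $W$ is an indecomposable capped endopermutation $kX$-module. The algebra $\End_k(W)(X)$ is a quotient of the local algebra $\End_{kX}(W)$. So Lemma \ref{l:split} gives $\End_k(W)(X)=k$, together with a homomorphism
\[\rho:\Gamma(W)\to k^\times\quad\text{such that}\quad\rho(1,a)=\Br_X(a).\]

\begin{nim}\label{n:triv}
For any $kX$-module $U$, set
\[U\{X\}=U^X/\{u\in U^X\mid \xi(u)=0\text{ for all }\xi\in(U^*)^X\}.\]
This is an additive functor, and $\dim U\{X\}$ is the multiplicity of $k$ as a direct summand of $U$. It vanishes on modules induced from proper subgroups, and it agrees with the Brauer construction on permutation modules.

An $X$-equivariant bilinear map $U_1\times U_2\to U_3$ induces a bilinear map $U_1\{X\}\times U_2\{X\}\to U_3\{X\}$. Indeed, if we fix an $X$-invariant vector in one variable, then an invariant linear form on $U_3$ gives an invariant linear form in the other variable.
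\end{nim}

\begin{nim}\label{n:mult}
Define
\[U\langle W\rangle=\Hom_k(W,U)\{X\},\]
and write $[f]$ for the class of $f\in\Hom_{kX}(W,U)$. Then $W\langle W\rangle=k$, and $[fa]=\Br_X(a)[f]$ for $a\in\End_{kX}(W)$.

The following argument is that of Benson and Carlson \cite{BC}. If $[f]\ne0$, then there is $f'\in\Hom_{kX}(U,W)$ such that $f'f$ has nonzero trace. Then $f'f$ is not nilpotent, hence it is invertible, and $W$ is a summand of $U$. It follows that $\dim U\langle W\rangle$ is the multiplicity of $W$ as a direct summand of $U$, and that the natural map $\End_{kX}(U)\to\End_k(U\langle W\rangle)$ is surjective.
\end{nim}

\begin{prop}\label{p:action}
Let $N$ be a finite group containing $X$ as a normal subgroup and stabilizing the isomorphism class of $W$. Then $U\mapsto U\langle W\rangle$ is an additive functor from $kN$-modules to $kN$-modules, with $C_N(X)$ acting by $n[f]=[nf]$. If $N\le K$ and $U$ is of basic type, then so is $U\langle W\rangle$.
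\end{prop}

\begin{proof}
For $n\in N$, choose $t$ such that $(c_n,t)\in\Gamma(W)$, and put
\[n[f]=\rho(c_n,t)\,[n\circ f\circ t^{-1}].\]
Another choice of $t$ differs by a unit of $\End_{kX}(W)$, so by \ref{n:mult} it gives the same result. Since $\rho$ is a homomorphism, this defines an action of $N$, natural in $U$. For $n\in C_N(X)$ we may take $t=1$.

For the last statement, it is enough to consider $U=\Ind_Y^NV$ as in \ref{n:type}. If $X\not\le Y$, then $\Res_XU$ is a sum of modules induced from proper subgroups, so $U\langle W\rangle=0$. If $X\le Y$, then $N$ permutes the summands $(n\otimes V)\langle W\rangle$ of $U\langle W\rangle$ transitively, and
\[U\langle W\rangle\simeq\Ind_Y^N(V\langle W\rangle).\]
Assume that $V\langle W\rangle\ne0$. Then $\Res_XV$ is capped. By \ref{n:triv} and \ref{n:mult}, there is a surjective homomorphism of $Y$-algebras
\[\End_k(V)(X)\to\End_k(V\langle W\rangle).\]
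It is injective, because the left hand side is a simple algebra by Lemma \ref{l:split}. The left hand side is also a permutation $kY$-module. Hence $V\langle W\rangle$ is an endopermutation $kY$-module.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Linked Brauer pairs and local equivalences}\label{sec4}

Here we prove Theorem \ref{thmA}. Let $M$ be a $\bar G$-graded Morita equivalence. By \ref{n:type}, we may assume that $\Od=k$.

\begin{nim}\label{n:setting}
Let $Q$ be a $p$-subgroup of $G$ such that $M$ is basic over $\bar Q$, and let
\[K^Q=\{(u,g')\in K\mid u\in Q\}.\]
We identify $H'$ with $1\times H'$, so that $K^Q/H'\simeq Q$. The restriction of $M$ to $K^Q$ is of basic type. We have $B\simeq\End_{kH'}(M)$ as $Q$-algebras, and hence $B^Q\simeq\End_{kK^Q}(M)$.

Let $X\le K$ be a twisted diagonal subgroup with projections $Q$ and $Q'$. Then $K^Q=H'\rtimes X$ and $\bar Q'=\bar Q$. Put $C=C_H(Q)$ and $C'=C_{H'}(Q')$, so that $C\times C'=C_{H\times H'}(X)$. For any indecomposable capped endopermutation $kX$-module $W$, the space $M\langle W\rangle$ is a $(B(Q),B'(Q'))$-bimodule, by \ref{n:triv}. Note that these data are symmetric in $G$ and $G'$.
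\end{nim}

\begin{prop}\label{p:morita}
With the above notation, the following hold.

{\rm 1)} Let $i$ be a primitive idempotent of $B^Q$. Then $\Br_Q(i)M\langle W\rangle\ne0$ if and only if $(X,W)$ is a vertex-source pair of the $kK^Q$-module $iM$.

{\rm 2)} There are central idempotents $\epsilon\in B(Q)$ and $\epsilon'\in B'(Q')$, possibly zero, such that $M\langle W\rangle=\epsilon M\langle W\rangle\epsilon'$ induces a Morita equivalence between $B(Q)\epsilon$ and $B'(Q')\epsilon'$.
\end{prop}

\begin{proof}
1) We have $\Br_Q(i)M\langle W\rangle=(iM)\langle W\rangle$, and this is nonzero if and only if $W$ is a summand of $\Res_X(iM)$. That is the case if $(X,W)$ is a vertex-source pair of $iM$.

Conversely, assume that $W$ is such a summand, and let $(X_1,W_1)$ be a vertex-source pair of $iM$. As $X_1\le K^Q$ is twisted diagonal, $|X_1|\le|Q|=|X|$. Now $W$ has vertex $X$ and is a summand of $\Res_X\Ind_{X_1}^{K^Q}W_1$. By the Mackey formula, $(X,W)$ is conjugate to $(X_1,W_1)$.

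2) For $kK^Q$-modules $U_1$ and $U_2$, composition induces a natural map
\[\Theta:\Hom_{kH'}(U_1,U_2)\{X\}\to\Hom_{kC'}(U_1\langle W\rangle,U_2\langle W\rangle).\]
Let $U_0=\Ind_X^{K^Q}W=kH'\otimes W$, and let $\iota:W\to U_0$ be the map $w\mapsto1\otimes w$. The group $X$ acts on the factor $kH'$ by conjugation. Therefore
\[U_0\langle W\rangle=(kH'\otimes\End_k(W))(X)\simeq kC'\]
is a free $kC'$-module with basis $[\iota]$. Moreover, $\alpha\mapsto\alpha\iota$ is an isomorphism of $kX$-modules from $\Hom_{kH'}(U_0,U_2)$ to $\Hom_k(W,U_2)$. Hence $\Theta$ is bijective for $U_1=U_0$. By additivity, if $U_1$ is a summand of a direct sum of copies of $U_0$, then $\Theta$ is bijective and $U_1\langle W\rangle$ is a projective $kC'$-module.

Decompose $M$ into indecomposable $kK^Q$-modules. Let $M_1$ be the sum of those with vertex-source pair $(X,W)$, and $M_2$ the sum of the others. Let $f\in B^Q$ be the projection onto $M_1$, and let $\epsilon=\Br_Q(f)$. By 1), we have $M_2\langle W\rangle=0$. So $M\langle W\rangle=M_1\langle W\rangle$ is a projective $kC'$-module, and the maps $\Theta$ for $U_1=M_1$ give
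\[\epsilon B(Q)\epsilon\simeq\End_{kC'}(M\langle W\rangle),\qquad(1-\epsilon)B(Q)\epsilon=0.\]
Since $B(Q)$ is a symmetric algebra, we also have $\epsilon B(Q)(1-\epsilon)=0$. Thus $\epsilon$ is central.

Exchanging the roles of $G$ and $G'$, we find that $M\langle W\rangle$ is a projective $kC$-module, and that $B'(Q')\epsilon'\simeq\End_{kC}(M\langle W\rangle)^{\mathrm{op}}$ for a central idempotent $\epsilon'$. A bimodule which is projective on both sides, and for which each of the two algebras is the endomorphism algebra over the other, induces a Morita equivalence.
\end{proof}

\begin{defn}
Let $X$, $Q$ and $Q'$ be as in \ref{n:setting}, and let $(Q,e)$ and $(Q',e')$ be Brauer pairs on $B$ and $B'$. The triple $(X,e,e')$ is \emph{linked} if $eM\langle W\rangle e'\ne0$ for some indecomposable capped endopermutation $kX$-module $W$.
\end{defn}

The group $K$ permutes the linked triples by conjugation. By Proposition \ref{p:morita}, if $(X,e,e')$ is linked by $W$, then $e'$ is determined by $X$, $W$ and $e$, and $eM\langle W\rangle e'$ induces a Morita equivalence between $kCe$ and $kC'e'$.

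\begin{prop}\label{p:linked}
Let $(Q,e)$ be a Brauer pair on $B$ such that $M$ is basic over $\bar Q$. There are linked triples $(X,e,e')$ in which $X$ projects onto $Q$, and they form a single $H'$-orbit. For each of them, $W$ is unique up to isomorphism.
\end{prop}

\begin{proof}
Choose a primitive idempotent $i\in B^Q$ such that $0\ne\Br_Q(i)\in B(Q)e$. Let $(X,W)$ be a vertex-source pair of the $kK^Q$-module $iM$. Then $X$ is twisted diagonal and $W$ is an endopermutation module. If $Q_0$ is the projection of $X$ to $Q$, then Higman's criterion gives $i\in\Tr_{Q_0}^Q(B^{Q_0})$, so $Q_0=Q$. By Proposition \ref{p:morita}.1) we have $eM\langle W\rangle\ne0$. This gives a linked triple $(X,e,e')$.

Let $(X_1,e,e_1')$ be another such triple, linked by $W_1$. Then $eM\langle W_1\rangle$ is a faithful $B(Q)e$-module, so it is not annihilated by $\Br_Q(i)$. Hence $(X_1,W_1)$ is also a vertex-source pair of $iM$. As $K^Q=H'X$, some $h'\in H'$ conjugates $(X,W)$ to $(X_1,W_1)$, and then it conjugates $e'$ to $e_1'$. If $X_1=X$, then $[h',X]\le H'\cap X=1$, and so $W_1\simeq W$.
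\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
Take a linked triple $(X,e,e')$ as in Proposition \ref{p:linked}, and let $\lambda:Q\to Q'$ be the isomorphism whose graph is $X$. The uniqueness statement and the final bijection follow from Proposition \ref{p:linked}, applied on both sides.

1) Let $\ddot N$ be the stabilizer of $(X,e,e')$ in $K$. It consists of the pairs
\[(g,g')\in N_G(Q,e)\times N_{G'}(Q',e')\quad\text{such that}\quad\bar g=\bar g'\ \text{ and }\ \lambda c_g=c_{g'}\lambda.\]
Given $g\in N_G(Q,e)$, choose $g'$ with $(g,g')\in K$. The conjugate of $(X,e,e')$ by $(g,g')$ is again a linked triple over $(Q,e)$. By Proposition \ref{p:linked}, we may multiply $g'$ by an element of $H'$ to obtain $(g,g')\in\ddot N$. So $\ddot N$ projects onto $N_G(Q,e)$, and by symmetry onto $N_{G'}(Q',e')$. This proves 1). It also shows that $\ddot N$ is the fibre product of these two groups over $E$.

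2) The group $\ddot N$ contains $X$ as a normal subgroup, and by Proposition \ref{p:linked} it stabilizes the isomorphism class of $W$. Hence $M\langle W\rangle$ is a $k\ddot N$-module, by Proposition \ref{p:action}. Since $\ddot N$ fixes $e$ and $e'$, the subspace
\[L=eM\langle W\rangle e'\]
is a direct summand of this module. Its restriction to $C\times C'$ induces a Morita equivalence between $kCe$ and $kC'e'$. So $L$ is an $E$-graded Morita equivalence.

Let $T\le E$ be such that $M$ is basic over $\bar Q\bar T$, and let $\ddot N_T$ be the preimage of $T$ in $\ddot N$. Then $X\ddot N_T\le K_{\bar Q\bar T}$, so $M$ is of basic type for the group $X\ddot N_T$. By Proposition \ref{p:action}, so is $L$. Restricting to $\ddot N_T$, we see that $L$ is basic over $T$.

3) Define $\delta'$ by $V_\delta\simeq L\otimes_{kC'}V_{\delta'}$, and apply \ref{n:graded} to $L$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
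\section{A central unit in the principal $2$-block of $G_q$}\label{sec5}

From now on $p=2$, and in this section $\Od=\Z_2$. Let $q$ be an odd prime power, let $F=\F_{q^2}$, and write $a^\phi=a^q$ for $a\in F$. We use the same notation for vectors and matrices. Put $2^n=(q^2-1)_2$, so that $n\ge3$ and $|H_q|_2=2^n$. Let $s\in\{q,-q\}$ be such that $s\equiv1\pmod4$. Then $(s+1)_2=2$, and therefore
\begin{equation}\label{eq:s}
s\equiv1+2^{n-1}\pmod{2^n}.
\end{equation}
Let $b$ be the principal block idempotent of $H_q$, and let $\cB_q=\Od H_qb$. As $|G_q:H_q|=2$, we have $\cA_q=\Od G_qb$.

\begin{nim}\label{n:inv}
The group $C_{H_q}(\phi)$ is $\PGL_2(q)$, which lies in $H_q$ because every element of $\F_q$ is a square in $F$. Hence $\phi$ has $q(q^2+1)/2$ conjugates in $G_q$, an odd number.

Let $u=h\phi$ be an involution in $G_q\setminus H_q$, so that $hh^\phi=1$. By Lang's theorem, $h=a^{-1}a^\phi$ for some $a\in\PGL_2(\overline{\F}_q)$, and $hh^\phi=1$ forces $a\in\PGL_2(F)$. Thus $u=a^{-1}\phi a$, and
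\[C_{H_q}(u)\simeq\PGL_2(q),\qquad C_{G_q}(u)\simeq\PGL_2(q)\times C_2.\]
If $u$ is an involution in $H_q$, then $C_{H_q}(u)$ is dihedral, and so $C_{G_q}(u)$ has a normal $2$-complement.
\end{nim}

\begin{nim}\label{n:chars}
For a character $\theta$ of $F^\times$ with $\theta(-1)=1$, consider the $\mathbb CH_q$-module
\[U_\theta=\{f:F^2\setminus\{0\}\to\mathbb C\mid f(av)=\theta(a)f(v)\text{ for all }a\in F^\times\},\]
where $(hf)(v)=f(h^{-1}v)$. Its character is $1+\St$ if $\theta=1$. If $\theta$ has order $2$, it is the sum of two rational valued irreducible characters $\eta_1$ and $\eta_2$ of degree $(q^2+1)/2$. Otherwise it is an irreducible character $\chi_\theta=\chi_{\theta^{-1}}$ of degree $q^2+1$. A diagonal automorphism of $H_q$ interchanges $\eta_1$ and $\eta_2$, and fixes $1$, $\St$ and the $\chi_\theta$.

The principal $2$-block consists of $1$, $\St$, $\eta_1$, $\eta_2$ and the $2^{n-2}-1$ characters $\chi_\theta$ for which the order of $\theta$ is a power of $2$ larger than $2$. It has three irreducible Brauer characters $1,\varphi_1,\varphi_2$, and on $2$-regular elements
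\begin{equation}\label{eq:dec}
\eta_i=1+\varphi_i,\qquad\St=1+\varphi_1+\varphi_2,\qquad\chi_\theta=2\cdot1+\varphi_1+\varphi_2;
\end{equation}
see \cite{Bu}.

Let $e_1,\dots,e_4$ be the central idempotents of $\mathbb Q_2H_q$ belonging to $1,\St,\eta_1,\eta_2$. Let $e_5=b-e_1-\dots-e_4$, which is the sum of the idempotents of the $\chi_\theta$ in the block. The idempotent of a character $\chi$, multiplied by $|H_q|/\chi(1)$, has integral coefficients. The first four characters have odd degree, and $(q^2+1)_2=2$. Hence
\begin{equation}\label{eq:cond}
2^ne_1,\ \dots,\ 2^ne_4,\ 2^{n-1}e_5\ \in\ Z(\cB_q).
\end{equation}
\end{nim}

\begin{lem}\label{l:values}
With a suitable numbering of $\eta_1$ and $\eta_2$, the characters $1,\St,\eta_1,\eta_2,\chi_\theta$ of the principal block extend to characters of $G_q$ whose values at $\phi$ are, up to sign,
\[1,\quad q,\quad q,\quad 1,\quad s+1.\]
\end{lem}

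\begin{proof}
An extension of $U_\theta$ to $G_q$ is given by an operator $J$ with $J^2=1$ and $Jh=h^\phi J$ for all $h\in H_q$. We compute traces in a basis of functions each supported on one line of $F^2$.

Assume first that $\theta^q=\theta$, and take $(J_+f)(v)=f(v^\phi)$. There are $q+1$ lines fixed by $\phi$, each spanned by a fixed vector. So $J_+$ has trace $q+1$.

Assume next that $\theta^q=\theta^{-1}\ne1$, and take
\[(J_-f)(v)=q^{-1}\sum_{\det(v^\phi,w)=1}f(w).\]
Then $J_-$ preserves $U_\theta$, and $J_-h=h^\phi J_-$. For nonzero vectors $v$ and $u$, the number of solutions $w$ of $\det(v,w)=\det(w,u)=1$ is $1$ if $u\notin Fv$, is $q^2$ if $u=-v$, and is $0$ otherwise. As $\theta\ne1$, the sum of $f$ over the nonzero vectors of any line is zero. Therefore
\[(J_-^2f)(v)=f(-v)+q^{-2}\sum_{u\notin Fv}f(u)=f(v).\]
The diagonal entry of $J_-$ at a line $Fv$ is $0$ if the line is fixed by $\phi$. For the other $q^2-q$ lines it is $q^{-1}\theta(d)^{-1}$, where $d=\det(v^\phi,v)$. Since $d^\phi=-d$, all these $d$ lie in one coset of $\F_q^\times$, and $d^2\in\F_q^\times$. The character $\theta$ is trivial on $\F_q^\times$, because $\theta^{q+1}=1$. So $\theta(d)$ is a constant sign, and $J_-$ has trace $\pm(q-1)$.

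Taking $\theta=1$ gives the values for $1$ and $\St$. If $\chi_\theta$ lies in the principal block, then the order of $\theta$ divides $2^{n-1}$, so $\theta^s=\theta$ by \eqref{eq:s}. We use $J_+$ if $s=q$ and $J_-$ if $s=-q$. In both cases the trace is $\pm(s+1)$.

Finally, let $\theta$ have order $2$, so that both operators are defined. Since $J_+$ has nonzero trace, it does not interchange the two constituents of $U_\theta$. Its traces $a_1,a_2$ on them satisfy $a_1+a_2=q+1$. By Schur's lemma, $J_-=\pm J_+$ on each constituent. The two signs differ, as $q+1\ne\pm(q-1)$. Hence $a_1-a_2=\pm(q-1)$, and $\{a_1,a_2\}=\{q,1\}$.
\end{proof}

We keep this numbering of $\eta_1$ and $\eta_2$. Let $y_q\in Z(\cA_q)$ be the product of $b$ with the class sum of $\phi$.

\begin{prop}\label{p:unit}
The element $y_q$ is a central unit of $\cA_q$, homogeneous of nontrivial degree, and $y_q^2=\sum_{j=1}^5w_j(s)^2e_j$, where
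\[(w_1(s),\dots,w_5(s))=\left(\frac{s(s^2+1)}2,\ \ \frac{s^2+1}2,\ \ s^2,\ \ s,\ \ \frac{s(s+1)}2\right).\]
\end{prop}

\begin{proof}
The ring $Z(\cA_q)$ is local, and $y_q$ has odd augmentation by \ref{n:inv}. So $y_q$ is a unit. On an extension $\tilde\chi$ of a character $\chi$ of $\cB_q$, it acts as the scalar
\[\frac{q(q^2+1)}2\cdot\frac{\tilde\chi(\phi)}{\chi(1)}.\]
By Lemma \ref{l:values}, these scalars are the $w_j(s)$ up to sign.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Morita equivalences that are not basic}\label{sec6}

Let $q$ and $r$ be odd prime powers with $(q^2-1)_2=(r^2-1)_2=2^n$. We write $s'$, $b'$, $\eta_i'$ and $e_j'$ for the objects attached to $r$ in Section \ref{sec5}. By \cite[Theorem 1.1]{KL} (see also \cite[Theorem 1.1]{KLTY}), the principal blocks of $H_q$ and $H_r$ over $\overline{\F}_2$ are Morita equivalent via a trivial source bimodule. We first descend this equivalence to $\Z_2$.

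\begin{lem}\label{l:base}
Let $\Od=\Z_2$. There is a trivial source $(\cB_q,\cB_r)$-bimodule $M$ inducing a Morita equivalence, such that the isomorphism $\zeta:Z(\cB_q)\to Z(\cB_r)$ defined by $zm=m\zeta(z)$ satisfies $\zeta(e_j)=e_j'$ for all $j$, after extension of scalars to $\mathbb Q_2$.
\end{lem}

\begin{proof}
Let $M_0$ be the above bimodule over $\overline{\F}_2$. By \eqref{eq:dec}, the diagonal Cartan invariant of the trivial module is $2^n$, while the other two equal $2^{n-2}+1$. So $M_0$ sends the trivial module to the trivial module. Hence $M_0$ has a trivial quotient as a module for $H_q\times H_r$, that is, it is a Scott module. Scott modules are defined over the prime field and lift to trivial source lattices. Thus $M_0\simeq\overline{\F}_2\otimes M$ for a trivial source $(\cB_q,\cB_r)$-bimodule $M$.

The bimodule $M$ is projective on both sides, since $M_0$ is. The maps $\cB_q\to\End_{\cB_r^{\mathrm{op}}}(M)$ and $\cB_r^{\mathrm{op}}\to\End_{\cB_q}(M)$ become bijective over $\overline{\F}_2$, so they are bijective. Therefore $M$ induces a Morita equivalence.

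The resulting bijection of irreducible characters preserves the number of modular constituents. By \eqref{eq:dec}, this number is $1,3,2,2,4$ for $1,\St,\eta_1,\eta_2,\chi_\theta$. Twisting $M$ by a diagonal automorphism of $H_r$ if necessary, we may assume that $\eta_i$ corresponds to $\eta_i'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
1) Every $\Od$ is a $\Z_2$-algebra, and principal blocks are defined over $\Z_2$. So we may assume that $\Od=\Z_2$. By \eqref{eq:s} we have $s\equiv s'\pmod{2^n}$. From
\[\frac{s^2-s'^2}2=(s-s')\frac{s+s'}2,\qquad\frac{s(s+1)-s'(s'+1)}2=\frac{s-s'}2(s+s'+1),\]
we obtain
\[w_j(s)\equiv w_j(s')\pmod{2^n}\ \ \text{ for }j\le4,\qquad w_5(s)\equiv w_5(s')\pmod{2^{n-1}}.\]
All these integers are odd. By \eqref{eq:cond}, the element
\[x=\sum_{j=1}^5\frac{w_j(s)}{w_j(s')}\,e_j'\]
therefore lies in $Z(\cB_r)$, and so does its inverse. Then $y'=xy_r$ is a central unit of $\cA_r$ of nontrivial degree. By Proposition \ref{p:unit} and Lemma \ref{l:base},
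\[y'^2=\sum_{j=1}^5w_j(s)^2e_j'=\zeta(y_q^2).\]

Consider the graded $(\cA_q,\cB_r)$-bimodule $\tilde M=\cA_q\otimes_{\cB_q}M$. Left multiplication by $y_q$ is a bimodule endomorphism of nontrivial degree, and its square is right multiplication by $y'^2$. Since $\cA_r=\cB_r\oplus\cB_ry'$ with $y'$ central, the rule $m\cdot y'=y_qm$ makes $\tilde M$ a graded $(\cA_q,\cA_r)$-bimodule. Its $1$-component $M$ is then an $\Od K$-module via $(g,g')m=gmg'^{-1}$, as required.

2) We may compare the local blocks over an algebraic closure of $k$. The principal $2$-block of $\PGL_2(q)$ has two simple modules, of dimensions $1$ and $q-1$ (see \cite{Er}). Its ordinary characters have degrees $1,1,q,q$, together with $2^{n-2}-1$ characters of degree $|s+1|$. A character of degree $q-1$, $q$ or $q+1$ contains the nontrivial Brauer character once, and the trivial one $0$, $1$ or $2$ times, respectively. So the Cartan matrix is
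\[C_+=\begin{pmatrix}2^n&2^{n-1}\\2^{n-1}&2^{n-2}+1\end{pmatrix}\qquad\text{or}\qquad C_-=\begin{pmatrix}4&2\\2&2^{n-2}+1\end{pmatrix},\]
according as $q\equiv1$ or $q\equiv-1\pmod4$. These matrices have different traces, as $n\ge3$.

By \ref{n:inv}, the principal block of $C_{G_q}(\phi)$ has Cartan matrix $2C_\pm$. If $u\in G_r\setminus H_r$ is an involution, then the principal block of $C_{G_r}(u)$ has Cartan matrix $2C_\mp$. If $u\in H_r$, it has only one simple module. This proves the first assertion.

Suppose that there is a basic Morita equivalence between $\cA_q$ and $\cA_r$, either graded by $G_q/H_q$ or ungraded. Apply Theorem \ref{thmA} to it, with $Q=\langle\phi\rangle$. By Brauer's third main theorem, the blocks $e$ and $e'$ are principal. Since $Q$ and $Q'$ have order $2$, their normalizers are their centralizers. Hence Theorem \ref{thmA}.2) contradicts the first assertion.
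\end{proof}

For $q=3$ and $r=5$, the two vectors in the proof are
\[w(-3)=(-15,\,5,\,9,\,-3,\,3),\qquad w(5)=(65,\,13,\,25,\,5,\,15),\]
and they are congruent modulo $(8,8,8,8,4)$. The two centralizers of $\phi$ are $S_4\times C_2$ and $S_5\times C_2$.

\begin{proof}[Proof of Corollary \ref{corC}]
1) By Theorem \ref{thmB}, the principal blocks of the groups $G_3^{\,a}\times G_5^{\,m-a}$, for $0\le a\le m$, are Morita equivalent. Let $u=(u_1,\dots,u_m)$ be an involution in such a group. The principal block of its centralizer is a tensor product. The $i$th factor has $3$ simple modules if $u_i=1$, one if $u_i$ is an involution in the simple subgroup, and $2$ if $u_i$ lies outside the simple subgroup. So this block has $2^m$ simple modules exactly when every $u_i$ lies outside the simple subgroup. In that case the trace of its Cartan matrix is $14^a\,22^{m-a}$. By Theorem \ref{thmA}, the number $a$ is invariant under basic Morita equivalences.

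2) Let $\tilde M$ be an $(\cA_3,\cA_5)$-bimodule inducing a Morita equivalence. Then $\tilde M\otimes_\Od\tilde M^*$ induces a self-equivalence of $\cA_3\otimes\cA_5$, with the action
\[(g,g')(m\otimes\mu)(h,h')=gmh'\otimes g'\mu h.\]
Its restriction to $(G_3\times1)\times(1\times G_5)$ is a direct sum of copies of $\tilde M$. If it were basic, then $\tilde M$ would be basic by \ref{n:type}, contrary to Theorem \ref{thmB}.
\end{proof}

The last proof adapts an idea of Mazur \cite{Maz}, who used a group automorphism that becomes inner in the group ring to obtain isomorphic group rings of infinite groups.

\begin{proof}[Proof of Theorem \ref{thmD}]
Let $z\in Z(\Z_2\Gamma b)$ be the product of $b$ with the class sum of $g$. As $g$ and $\phi$ act in the same way on $H_q$, we have $z^2=y_q^2g^2$. Hence
\[z^4=\sum_{j=1}^5w_j(s)^4e_j.\]
By \eqref{eq:s}, we have $w_j(s)\equiv1\pmod{2^{n-1}}$ for $j\le4$, and $w_5(s)\equiv1\pmod{2^{n-2}}$. So the fourth powers are congruent to $1$ modulo $2^{n+1}$ and $2^n$, respectively. By \eqref{eq:cond}, it follows that $z^4-b\in2\Z_2H_qb$. Since $\Od$ has characteristic $2$, the image of $z$ in $\Od\Gamma b$ is a central unit of order $4$ and degree $\bar g$. Thus
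\[\Od\Gamma b=\bigoplus_{j=0}^3\cB_qz^j\simeq\cB_q\otimes\Od C_4\]
as graded algebras.

Let $D$ be a Sylow $2$-subgroup of $C_{H_q}(\phi)=\PGL_2(q)$. It is dihedral of order $2^n$, so it is a Sylow $2$-subgroup of $H_q$. Then $P=D\times\langle g\rangle$ is a Sylow $2$-subgroup of $\Gamma$, and both blocks have defect group $D_{2^n}\times C_4$.

The centre of the fusion system of $H_q\times C_4$ contains an element of order $4$. Suppose that an element $u$ of order $4$ is central in $\mathcal F_P(\Gamma)$. Then $\mathcal F_P(\Gamma)=\mathcal F_P(C_\Gamma(u))$, and $u=tg^{\pm1}$ with $t\in Z(D)$. The element $u$ acts on $H_q$ as the involution $t\phi$. By \ref{n:inv},
\[C_\Gamma(u)=C_{H_q}(t\phi)\times\langle u\rangle\simeq\PGL_2(q)\times C_4.\]
By the focal subgroup theorem, the focal subgroup of $\mathcal F_P(C_\Gamma(u))$ has order $|\PSL_2(q)|_2=2^{n-1}$. But the focal subgroup of $\mathcal F_P(\Gamma)$ is $P\cap H_q=D$, of order $2^n$. This contradiction shows that the two fusion systems are not isomorphic.
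\end{proof}

\begin{rem}
Two questions remain open. Our examples rest on the fact that $q^2$ does not determine $q$ modulo $4$, and we do not know whether, for odd $p$, there is a Morita equivalence between blocks in characteristic zero that is not basic. Nor do we know whether Morita equivalent blocks in characteristic zero always have isomorphic defect groups and fusion systems. Theorem \ref{thmB} shows that this cannot be proved by showing that they are related by a basic equivalence.
\end{rem}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\end{document}
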